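# Privately Learning Halfspaces Online

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the number of mistakes needed to learn small-margin halfspaces online with differential privacy. For halfspaces in $\mathbb R^d$ with margin $\gamma\le d^{-3}$, the answer is $\tilde\Theta(d^{3/2}\log(1/\gamma)/\varepsilon)$. For linear threshold functions on the Boolean cube it is $\tilde\Theta(d^{5/2}/\varepsilon)$. In both cases privacy multiplies the classical mistake bound by $\sqrt d/\varepsilon$. Our learner is proper, runs in polynomial time, and tolerates adaptive adversaries. Our lower bound applies even to improper, computationally unbounded learners facing an oblivious adversary. The learner is a cutting-plane method with a secret preconditioner on which no example has much influence. The lower bound rests on showing that private algorithms cannot compress fresh samples from an ill-conditioned Gaussian.

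## 1 Introduction

Learning a linear classifier from a stream of labeled examples is one of the oldest problems in machine learning. In the *mistake-bound model* [Lit88], the learner announces a hypothesis, receives an example, and is charged if the hypothesis misclassifies it. If the examples lie in the unit ball of $\mathbb R^d$ and are separable with margin $\gamma$, cutting-plane methods make $O(d\log(d/\gamma))$ mistakes in polynomial time [MT94, Vai96]. The logarithmic dependence on $\gamma$ is essential, since even on the Boolean cube the margin can be exponentially small.

When the examples belong to individuals, the announced hypotheses can expose them. For instance, the difference between two consecutive Perceptron hypotheses is a data point. Golowich and Livni [GL21] therefore required the whole sequence of hypotheses to be *differentially private*. They showed that every online learnable class remains learnable. The cost of this requirement is much less well understood, even for halfspaces.

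> *Example:* Linear threshold functions on $\{0,1\}^d$ can be learned non-privately with $\tilde\Theta(d^2)$ mistakes. The private Winnow algorithm [BF26] is efficient, but its mistake bound is polynomial in the inverse margin, and hence exponential in $d$ here. The private experts algorithm of [AFKT23] makes $\tilde O(d^3/\varepsilon)$ mistakes. However, it enumerates $2^{\Theta(d^2)}$ functions, and its mistake bound requires the stream to be fixed in advance. Known lower bounds are only quadratic in $d$.

Lyu [Lyu25] asked for the tight mistake bound of private online learning, and for the cost of facing an adaptive adversary. We answer both questions for halfspaces:

- We give a polynomial-time private learner that makes $\tilde O(\sqrt d/\varepsilon)$ times as many mistakes as the best cutting-plane methods, against any adaptive adversary.
- We prove that this factor is necessary for every private learner, even against an oblivious adversary.

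### 1.1 Our Results

A sequence of examples $(x_t,y_t)\in\mathbb R^d\times\{\pm1\}$ has *margin* $\gamma$ if $\|x_t\|\le1$ for all $t$ and some unit vector $w^*$ satisfies $y_t\langle w^*,x_t\rangle\ge\gamma$ for all $t$. The length of the sequence is $T$. Tildes hide polylogarithmic factors in $d$, $T$, $1/\delta$ and the inverse failure probability.

#### 1.1.1 An Efficient Private Learner

**Theorem 1.1.** *Let $d\ge2$, $\varepsilon\in(0,1]$ and $\delta,\beta\in(0,\frac12]$. There is a polynomial-time online learner that announces halfspaces and is $(\varepsilon,\delta)$-differentially private under adaptively chosen inputs. Against any adaptive adversary whose final sequence has margin $\gamma$, with probability at least $1-\beta$ it makes*
$$O\!\left(\frac{d^{3/2}\log(d/\gamma)}{\varepsilon}\cdot\sqrt{\log d}\cdot\log\frac{dT}{\delta\beta}\right)$$
*mistakes.*

The learner does not need to know $\gamma$, and it is private on all inputs, separable or not. The adversary may see the current hypothesis before choosing an example, and may choose $w^*$ in hindsight. Running time counts arithmetic operations on reals, with exact Gaussian and Laplace sampling.

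#### 1.1.2 Lower Bounds

**Theorem 1.2.** *Let $d$ be sufficiently large, $\gamma\le d^{-3}$, $1/d\le\varepsilon\le1$ and $\delta\le(\varepsilon/d)^4$. There is*
$$T_0=\Theta\!\left(\frac{d^{3/2}\log(1/\gamma)}{\varepsilon\log^8d}\right)$$
*such that, for $T\ge T_0$, every $(\varepsilon,\delta)$-differentially private online learner makes at least $T_0/8$ mistakes in expectation on some fixed sequence with margin $\gamma$. The learner may announce arbitrary functions.*

The same arguments determine the mistake bound over a grid, with no margin assumption.

**Theorem 1.3.** *Let $d,\varepsilon,\delta$ be as in Theorem 1.2, with $\delta>0$, and let $X\ge1$ be an integer. Affine threshold functions on $\{0,\dots,X\}^d$ can be privately learned online in polynomial time with $\tilde O(d^{5/2}\log(X+1)/\varepsilon)$ mistakes. Every private learner makes $\Omega\big(d^{5/2}\log(X+1)/(\varepsilon\log^{9.5}d)\big)$ expected mistakes on some realizable sequence whose length is of the same order.*

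#### 1.1.3 Comparison to Known Bounds

Applying [AFKT23] to a net of the sphere gives $\tilde O((d\log(1/\gamma))^{3/2}/\varepsilon)$ mistakes, in exponential time and against oblivious adversaries. Theorem 1.1 improves the dependence on $\gamma$, the running time, and the adversary model simultaneously.

For a class of Littlestone dimension $L$, the learner of [Lyu25] makes $\tilde O(L^{9.5}/\varepsilon)$ mistakes against oblivious adversaries. The learner of [LWY25] handles adaptive adversaries with a bound doubly exponential in $L$. The lower bounds of [CLNSS24, DSS24, San26] show that the number of mistakes must grow with $T$, but they are at most linear in $L$.

Theorem 1.2 has no offline analogue. For private PAC learning at constant accuracy, the exponential mechanism needs only $O(d\log(1/\gamma)/\varepsilon)$ examples [KLNRS11]. The extra factor $\sqrt d$ is the price of announcing many different hypotheses.

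### 1.2 Techniques

#### 1.2.1 The Learner

**First Attempt: Noisy Cuts.** Privately averaging unit vectors to constant Euclidean error takes about $\sqrt d/\varepsilon$ of them. It is natural to collect that many mistakes, average them, and pass the average to a cutting-plane method. But the mistakes may cancel, so that their average is mostly noise. Moreover, the ellipsoid method uses $d^2\log(1/\gamma)$ cuts, which is too many. Faster methods keep old constraints, and these can become very influential later.

**A Secret Preconditioner.** We instead take noisy Newton steps, as in the online Newton method [HAK07]. The steps are preconditioned by a secret matrix $H$ built from past mistakes. The noise has covariance proportional to $H^{-1}$, which hides an example as long as its leverage in $H$ is small [BBDS12, AKTVZ23, BHS23]. We *retire* an example, halving its weight in every later round, if its leverage grows, if the hypothesis drifts far from it, or if it exhausts an individual privacy budget of the kind used in [FZ21].

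The main point is that retirement does not destroy progress. An exact identity for the Newton steps, together with a determinant argument like that of [DV04], shows that at least half of the examples never retire. These examples make $\det H$ grow at the optimal rate. Every $O(d\log d)$ rounds we release a rough approximation of $H$, adopt it as the new geometry, and discard the stored examples. This outer loop is a form of recursive private preconditioning [KLSU19].

#### 1.2.2 The Lower Bound

**Accurate Hypotheses Compress the Data.** Our examples contain Gaussian noise that is large overall but small on a hidden subspace containing $w^*$. Over $\Theta(d)$ stages we add new random directions to the examples, each of which ruins the current hypothesis. If the learner recovers, then comparing its old and new hypotheses reveals whether a fresh example contains the newest direction. We deduce that the hypotheses reduce the entropy of a fresh Gaussian sample by $\Omega(d)$.

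**Private Algorithms Cannot Compress.** Fingerprinting [BUV14, CWZ23] bounds what a private output reveals about small relative changes of a covariance matrix. Exchanging a large direction with a small one is not such a change. We therefore arrange the spectrum in $\log d$ geometrically spaced blocks, and run a Gibbs sampler on the posterior that mixes only adjacent blocks. Log-Sobolev inequalities turn the fingerprinting bound into an entropy bound for each move (compare [ALPC19]). After polylogarithmically many moves, the hidden subspace has been forgotten.

### 1.3 Additional Related Work

*Private Linear Programming.* Kaplan et al. [KMMST25] and Ene et al. [ENNV25] give polynomial-time private versions of the rescaled Perceptron. These algorithms are offline and repeatedly scan a fixed set of constraints.

*Private Prediction.* If the learner releases only a label to the owner of the current example, a generic reduction to non-private learning is available [KMMNS23]. We study the stronger requirement that the hypotheses themselves be released.

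*Covariance Estimation.* Privately estimating a Gaussian covariance in spectral norm requires about $d^{3/2}$ samples [KMS22, Nar24]. Those bounds concern algorithms that output an accurate matrix. We need a bound for arbitrary outputs.

## 2 Preliminaries

At time $t$ the learner announces $h_t:\mathbb R^d\to\{\pm1\}$ and then receives $(x_t,y_t)$. It makes a mistake if $h_t(x_t)\ne y_t$.

Two laws $P,P'$ are *$(\varepsilon,\delta)$-close* if $P(E)\le e^\varepsilon P'(E)+\delta$ for all events $E$, and vice versa. The learner is *$(\varepsilon,\delta)$-differentially private (DP)* if the laws of $(h_1,\dots,h_T)$ on any two sequences differing in one example are $(\varepsilon,\delta)$-close.

Privacy *under adaptive inputs* [JRSS23] is stronger. The adversary chooses examples interactively and, at one time of its choice, submits two examples, of which the learner receives one. The adversary's views in the two cases must be $(\varepsilon,\delta)$-close.

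We write $\|v\|_H=\sqrt{v^\top Hv}$, and $\operatorname{ent}$ denotes differential entropy. Logarithms are natural unless indicated, and $c,C$ are absolute constants.

**Fact 2.1 (AboveThreshold [DR14, Section 3.6]).** *There is an $(\varepsilon,0)$-DP algorithm that reads up to $T$ bits and decides when to stop. Given a threshold $B$, with probability $1-\zeta$ it does not stop while the sum is below $B-\alpha$, and it does not continue once the sum exceeds $B+\alpha$. Here $\alpha=8\log(2T/\zeta)/\varepsilon$.*

**Fact 2.2 (Gaussian concentration; see [Ver18]).** *Let $\hat S$ be the empirical second moment of $r$ samples from $\mathcal N(0,S)$.*

1. *For fixed $a$, we have $\frac12\|a\|_S\le\|a\|_{\hat S}\le2\|a\|_S$ except with probability $2e^{-cr}$.*
2. *If $r\ge C(d+\Lambda)$, then $\frac12S\preceq\hat S\preceq2S$ except with probability $2e^{-\Lambda}$.*

We also use the Chernoff bound for martingales. If the increments are conditionally centered Gaussians whose variances sum to at most $V$, then the sum exceeds $\sqrt{2V\Lambda}$ in absolute value with probability at most $2e^{-\Lambda}$.

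**Fact 2.3 (Log-Sobolev inequalities; see [Led01] and [Mec19, Chapter 5]).** *Let $P$ have a smooth positive density $f$ with respect to $\mu$. Then $\mathrm{KL}(P\|\mu)\le\alpha\,\mathbb E_P\|\nabla\log f\|^2$, where $\alpha=\frac12$ for the standard Gaussian measure and $\alpha=C/b$ for Haar measure on $SO(2b)$ with the Frobenius metric. Consequently, if $\mu$ is Haar measure on a product of copies of $SO(2b)$ and $F$ is $1$-Lipschitz in the $\ell_2$-sum of the metrics, then every law $P$ satisfies*
$$\mathbb E_PF\le\mathbb E_\mu F+C\sqrt{\mathrm{KL}(P\|\mu)/b}.$$

## 3 A Private Online Learner for Halfspaces

In this section we prove Theorem 1.1.

### 3.1 A Private Cutting-Plane Method

Choose constants $C_1,C_2,C_3,C_4$, each sufficiently large in terms of the previous ones. Set $\kappa=10^{-5}$ and
$$J=\lceil C_1d\log(2d)\rceil,\quad \Lambda=\Big\lceil C_2\log\frac{dT}{\delta\beta}\Big\rceil,\quad \sigma=\frac1{C_3\sqrt{J\Lambda}},\quad \tau=\frac{\varepsilon}{C_4\Lambda\sqrt J},\quad B=\frac\kappa\tau .$$

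The learner calls Algorithm 1 repeatedly, passing each output to the next call, until the stream ends. The first input is $(0,\kappa^2I/4)$. Examples with $x=0$ are ignored and are not counted in Step 1. They cannot occur in a sequence with positive margin.

---

**Algorithm 1: Epoch$(w_1,H_0)$**

Start with no stored examples. For rounds $j=1,\dots,J$:

1. **Collect.** Announce $x\mapsto\operatorname{sign}\langle w_j,x\rangle$ until a fresh AboveThreshold, run on the mistake indicators with threshold $B$ and privacy parameter $\varepsilon/8$, stops. Let $\mathcal B_j$ index these mistakes, and put $a_i=y_ix_i$.

2. **Measure.** Draw $z_1,\dots,z_\Lambda\sim\mathcal N(0,H_{j-1}^{-1})$. Define $\operatorname{len}_j(a)=\big(\frac1\Lambda\sum_k\langle a,z_k\rangle^2\big)^{1/2}$.

3. **Retire.** Each stored example $i$ has a vector $u_i$ and an entry round $j_i$. Write $s_{ij}=\langle u_i,w_j-w_{j_i}\rangle$. An active example becomes permanently retired if
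   - (a) $\operatorname{len}_j(u_i)>12$, or
   - (b) $|s_{ij}|>1/4$, or
   - (c) $\sum_{k=j_i}^{j-1}\langle u_i,\Delta_k\rangle^2>1$.

   Set $\omega_{ij}=\omega_{i,j-1}/2$ for every retired example, and $\omega_{ij}=\tau$ for every active one.

4. **Store.** Store each $i\in\mathcal B_j$ as active, with $j_i=j$, $u_i=a_i/\operatorname{len}_j(a_i)$ and $\omega_{ij}=\tau$.

5. **Step.** Let
$$H_j=H_0+\sum_i\omega_{ij}u_iu_i^\top,\qquad m_j=\tau H_j^{-1}\sum_{i\in\mathcal B_j}u_i .$$
Draw $\Delta_j\sim\mathcal N(m_j,\sigma^2H_j^{-1})$ and set $w_{j+1}=w_j+\Delta_j$.

Let $\hat\Sigma$ be the empirical second moment of $J\Lambda$ samples from $\mathcal N(0,H_J^{-1})$.

**Return** $\big(w_{J+1},\ \frac{\kappa^2}{2J^2}\hat\Sigma^{-1}\big)$.

---

There are at most $T$ rounds in total, each consisting of elementary matrix computations, so the running time is polynomial. We set $\omega_{ij}=0$ for $j<j_i$ and write
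$$N_j=\tau\sum_{i\in\mathcal B_j}u_iu_i^\top,\qquad \zeta_j=\Delta_j-m_j,\qquad \ell_{ij}=\omega_{ij}\|u_i\|_{H_j^{-1}}^2 .$$
We call $\ell_{ij}$ the *leverage* of example $i$.

### 3.2 Regularity Conditions

Call a run *regular* if the following hold throughout.

- **(R1)** No batch ever exceeds $2B$ mistakes, and every completed batch has at least $B/2$.
- **(R2)** Every computed value $\operatorname{len}_j(a)$ is within a factor $2$ of $\|a\|_{H_{j-1}^{-1}}$. Also $\frac12H_J^{-1}\preceq\hat\Sigma\preceq2H_J^{-1}$.
- **(R3)** $\|\zeta_j\|_{H_j}\le\kappa/4$, and $|\langle u_i,\zeta_j\rangle|\le\sigma\sqrt\Lambda\,\|u_i\|_{H_j^{-1}}$ for every stored $i$.

Each vector in (R2) and (R3) is determined before the Gaussian draws that test it. Facts 2.1 and 2.2, Gaussian tail bounds and a union bound show that a run is regular except with probability $CT^2e^{-c\Lambda}\le\min(\delta,\beta)/8$. This holds for every adversary, whether or not its examples are separable.

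**Lemma 3.1.** *In a regular run, for all $i$ and $j$:*

1. $\frac12H_{j-1}\preceq H_j-N_j\preceq H_{j-1}$ *and* $N_j\preceq8\kappa H_{j-1}$.
2. $\ell_{ij}\le34^2\tau$.
3. $\|m_j\|_{H_j}\le6\kappa$ *and* $\|\Delta_j\|_{H_j}\le6\kappa$.
4. $\sqrt{\omega_{ij}}\,|\langle u_i,m_j\rangle|$ *and* $\sqrt{\omega_{ij}}\,|\langle u_i,\Delta_j\rangle|$ *are at most* $\sqrt\tau/100$.

*The bounds not involving $\Delta_j$ need regularity only up to the moment before $\Delta_j$ is drawn.*

*Proof.* Old weights stay fixed or halve. There are at most $2B$ new vectors, each with $\|u_i\|_{H_{j-1}^{-1}}\le2$. This proves item 1.

If $i$ is active in round $j$, then $\|u_i\|_{H_{j-1}^{-1}}\le24$, so $\ell_{ij}\le2\cdot24^2\tau\le34^2\tau$. If $i$ is retired, its weight halves while $H_j^{-1}\preceq2H_{j-1}^{-1}$, so $\ell_{ij}\le\ell_{i,j-1}$. Item 2 follows by induction.

Next, $\|m_j\|_{H_j}\le\tau\cdot2B\cdot2\sqrt2<5.7\kappa$, and (R3) gives item 3. Item 4 follows from items 2 and 3 by Cauchy–Schwarz, since $34\cdot6\kappa<1/100$. ∎

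### 3.3 Privacy Analysis

We first bound the total effect of one example on the Newton steps.

**Lemma 3.2.** *If the run is regular until $\Delta_k$ is about to be drawn, then every stored example satisfies*
$$\sum_{j\le k}\omega_{ij}\langle u_i,m_j\rangle^2\le C\tau .$$

*Proof.* Let $j'\le k$ be the last round in which $i$ is active. Round $j'$ contributes at most $\tau$ by Lemma 3.1. By rule (c), condition (R3) and the leverage bound, the earlier rounds contribute at most
$$2\tau\sum_{j_i\le j<j'}\big(\langle u_i,\Delta_j\rangle^2+\langle u_i,\zeta_j\rangle^2\big)\le2\tau+2J\sigma^2\Lambda\cdot34^2\tau\le C\tau .$$

Now let $j>j'$. Cauchy–Schwarz over the batch gives
$$\langle u_i,m_j\rangle^2\le2\kappa\,u_i^\top H_j^{-1}N_jH_j^{-1}u_i\le2\kappa\,u_i^\top\big((H_j-N_j)^{-1}-H_j^{-1}\big)u_i .$$
The second inequality uses $X\preceq(I-X)^{-1}-I$ for $0\preceq X\prec I$. Since $\omega_{ij}=\omega_{i,j-1}/2$ and $H_j-N_j\succeq H_{j-1}/2$, we obtain
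$$\omega_{ij}\langle u_i,m_j\rangle^2\le2\kappa(\ell_{i,j-1}-\ell_{ij}).$$
These terms telescope to at most $2\kappa\cdot34^2\tau$. ∎

**Theorem 3.3.** *The learner is $(\varepsilon,\delta)$-DP under adaptive inputs.*

*Proof.* We may fix the adversary's randomness. Compare a run that receives one of the two challenge examples with a run that receives an ignored example instead. We show that their *transcripts*, consisting of all stopping decisions and all Gaussian draws, are $(\varepsilon/4,\delta/4)$-close. Applying this twice proves the theorem.

The transcript determines all hypotheses, and hence all examples. It also determines the input to every epoch. For each mistake $i$, the vector $u_i$ and the weights $\omega_{ij}$ are functions of $a_i$ and the transcript alone.

Given a common transcript prefix, the two runs therefore differ only if the challenge is a mistake $i$, and only during its epoch. The differences are:

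- one input bit of one AboveThreshold;
- the term $\omega_{ij}u_iu_i^\top$ in $H_j$;
- the term $\tau u_i$ in $H_jm_j$, for $j=j_i$.

The first contributes at most $\varepsilon/8$ to the log-likelihood ratio.

Let $P$ be either run and $P'$ the other. All quantities below refer to $P$. If $P$ does not receive example $i$, we still compute $u_i$, $\omega_{ij}$ and $\ell_{ij}$, and include $i$ in (R2) and (R3). The proofs of Lemmas 3.1 and 3.2 never use that $i$ itself contributes to $H_j$, so they still apply.

Consider a Gaussian draw $z$ on which the runs differ. Let $\xi$ be $\langle u_i,z\rangle$, standardized to be $\mathcal N(0,1)$ under $P$ given the past. Then the conditional density ratio has the form
$$\frac{dP'}{dP}\propto\exp(p\xi+q\xi^2/2),$$
where $p,q$ are determined by the past. For the centered draws, $p=0$ and $|q|$ is a leverage of $i$. For $\Delta_j$,
$$|q|=\ell_{ij},\qquad |p|=\frac{\|u_i\|_{H_j^{-1}}}{\sigma}\,\Big|\tau\mathbf 1[j=j_i]-\omega_{ij}\langle u_i,m_j\rangle\Big| .$$
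In particular, $\sigma^2p^2\le2\ell_{ij}\big(\tau\mathbf 1[j=j_i]+\omega_{ij}\langle u_i,m_j\rangle^2\big)$.

An epoch has at most $3J\Lambda$ draws. By Lemmas 3.1 and 3.2, until regularity first fails we have $|q|\le34^2\tau$ and
$$\sum(p^2+q^2)\le C\tau^2(\sigma^{-2}+J\Lambda)\le\frac{\varepsilon^2}{512\Lambda}.\tag{1}$$

For $|q|\le\frac12$, put
$$\psi(p,q)=\log\mathbb E\,e^{p\xi+q\xi^2/2}=-\frac12\log(1-q)+\frac{p^2}{2(1-q)}\le\frac q2+\frac{q^2}2+p^2 .$$
The privacy loss of the draw is $Z=\psi(p,q)-p\xi-q\xi^2/2$. Take $t=16\Lambda/\varepsilon$, so that $t\ge1$ and $t|q|\le\frac12$. Given the past,
$$\log\mathbb E\,e^{tZ}=t\psi(p,q)+\psi(-tp,-tq)\le2t^2(p^2+q^2).$$

Stop summing the losses when regularity first fails. By (1) and Markov's inequality, the stopped sum exceeds $\varepsilon/8$ with probability at most $e^{\Lambda-2\Lambda}\le\delta/8$. Hence the log-likelihood ratio of the whole transcript exceeds $\varepsilon/4$ with $P$-probability at most $\delta/4$. This gives the required closeness. ∎

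### 3.4 Analysis of One Epoch

Fix a completed epoch. Call $v$ a *candidate* if $\|v-w_1\|_{H_0}\le\kappa$ and $\langle a_i,v\rangle\ge0$ for every mistake $i$ of the epoch. A mistake satisfies $\langle a_i,w_{j_i}\rangle\le0$, so for a candidate
$$s_i^*:=\langle u_i,v-w_{j_i}\rangle\ge0 .$$

Define the nonnegative quantities
$$E_i=\omega_{iJ}s_{i,J+1}^2+\sum_{j=j_i+1}^J(\omega_{i,j-1}-\omega_{ij})s_{ij}^2,\qquad \mathcal E=\|w_{J+1}-w_1\|_{H_0}^2+\sum_iE_i,$$
and let $Q=50\kappa^2J$. The next lemma bounds both the slack of every candidate and the drift of the hypothesis.

**Lemma 3.4.** *With probability at least $1-\beta$, the run is regular and, in every completed epoch, every candidate satisfies*
$$\tau\sum_is_i^*+\mathcal E\le Q.\tag{2}$$

*Proof.* Put
$$F_j=H_0(w_j-w_1)+\sum_i\omega_{ij}s_{ij}u_i,\qquad \lambda_i=\tau-\sum_j\omega_{ij}\langle u_i,m_j\rangle .$$
Then
$$H_j(v-w_j)=H_0(v-w_1)+\sum_i\omega_{ij}s_i^*u_i-F_j .$$
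The inner product of the left side with $m_j$ is $\tau\sum_{i\in\mathcal B_j}s_i^*$. Summing over $j$ gives
$$\sum_i\lambda_is_i^*=\sum_j\langle m_j,H_0(v-w_1)\rangle-\sum_j\langle\Delta_j,F_j\rangle+\sum_j\langle\zeta_j,F_j\rangle.\tag{3}$$
We bound the three sums on the right and then the coefficients $\lambda_i$. All martingales below are stopped when regularity first fails.

*The first sum.* Since $H_0\preceq H_j$, it is at most $6\kappa^2J$.

*The second sum.* Expanding squares,
$$2\langle\Delta_j,F_j\rangle+\|\Delta_j\|_{H_j}^2=\|w_{j+1}-w_1\|_{H_0}^2-\|w_j-w_1\|_{H_0}^2+\sum_i\omega_{ij}(s_{i,j+1}^2-s_{ij}^2).$$
Since $s_{i,j_i}=0$, summation by parts shows that the right sides add up to $\mathcal E$. Thus
$$\sum_j\langle\Delta_j,F_j\rangle\ge\mathcal E/2-18\kappa^2J .$$

*The third sum.* Let $D_j^2=\|w_j-w_1\|_{H_0}^2+\sum_i\omega_{ij}s_{ij}^2$. Cauchy–Schwarz gives $\|F_j\|_{H_j^{-1}}\le D_j$. Weights never increase after entry, and new examples have $s_{ij}=0$. The triangle inequality therefore gives $D_{j+1}\le D_j+\|\Delta_j\|_{H_j}$, so $D_j\le6\kappa J$.

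The third sum is thus a martingale with total variance at most $36\sigma^2\kappa^2J^3$. Except with probability $2e^{-\Lambda}$, it is at most $6\sqrt2\,\kappa J/C_3\le\kappa^2J$.

*The coefficients.* The martingale $\sum_j\omega_{ij}\langle u_i,\zeta_j\rangle$ has total variance at most $34^2J\sigma^2\tau^2$. Its absolute value is at most $\tau/10$, except with probability $2e^{-\Lambda}$.

In $\sum_j\omega_{ij}\langle u_i,\Delta_j\rangle$, the active rounds telescope to $\tau s_{i,j'+1}$, where $j'$ is the last active round. By rule (b) and Lemma 3.1, this is at most $0.26\tau$ in absolute value. The retired rounds contribute at most $\sum_{k\ge1}2^{-k/2}\tau/100\le0.03\tau$. Therefore $\lambda_i\ge\tau/2$.

Substituting these bounds in (3) and using $s_i^*\ge0$ proves (2). There are at most $2T$ martingales in the whole run, and none depends on $v$. A union bound gives the claim for all candidates simultaneously. ∎

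**Lemma 3.5.** *On the event of Lemma 3.4, every candidate satisfies $\|v-w_{J+1}\|_{H_J}\le J$.*

*Proof.* Let $\rho=\|v-w_{J+1}\|_{H_J}$ and $r_i=\langle u_i,v-w_{J+1}\rangle=s_i^*-s_{i,J+1}$. Then
$$r_i^2\le s_{i,J+1}^2+2r_is_i^*,\qquad \omega_{iJ}|r_i|\le\sqrt{\omega_{iJ}\ell_{iJ}}\,\rho\le34\tau\rho .$$
Consequently
$$\rho^2=\|v-w_{J+1}\|_{H_0}^2+\sum_i\omega_{iJ}r_i^2\le2\kappa^2+2\mathcal E+68\rho\,\tau\sum_is_i^*\le3Q+68\rho Q .$$
If $\rho\ge1$, this gives $\rho\le71Q\le J$. If $\rho<1$, there is nothing to prove. ∎

**Lemma 3.6.** *On the event of Lemma 3.4, every completed epoch that has a candidate satisfies*
$$\log\det H_J-\log\det H_0\ge\kappa J/36 .$$

*Proof.* Let $n$ be the number of stored examples, so that $\tau n\ge\kappa J/2$. We first show that at most $n/2$ of them retire.

An example retired by rule (b) has $E_i\ge\tau/32$. An example retired by rule (c) contributes at least $\tau$ to $\sum_j\|\Delta_j\|_{H_j}^2$, which is at most $Q$. These two rules therefore retire at most $33Q/\tau\le3300\kappa n\le n/4$ examples.

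For rule (a), concavity of $\log\det$ gives
$$\log\det H_j-\log\det H_{j-1}\le\operatorname{tr}\big(H_{j-1}^{-1}(H_j-H_{j-1})\big)\le4\tau|\mathcal B_j|-\frac12\sum_{i\text{ retired}}\ell_{i,j-1}.$$
An example retired by rule (a) in round $j$ has $\ell_{i,j-1}\ge36\tau$. Sum over $j$ and use $H_J\succeq H_0$. It follows that this rule retires at most $4n/18<n/4$ examples.

Now start from $H_0$ and add the terms $\tau u_iu_i^\top$ of the examples that never retire, in order of arrival. Just before $i\in\mathcal B_j$ is added, the current matrix is at most $H_{j-1}+N_j\preceq2H_{j-1}$. By (R2), $\|u_i\|_{H_{j-1}^{-1}}^2\ge\frac14$. Each addition therefore increases the log-determinant by at least $\log(1+\tau/8)\ge\tau/9$.

The final matrix is at most $H_J$, and the total increase is at least $\tau n/18\ge\kappa J/36$. ∎

### 3.5 Putting It Together

*Proof of Theorem 1.1.* Privacy is Theorem 3.3. For the mistake bound, work on the event of Lemma 3.4, and let $w^*$ witness the margin of the final sequence.

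The $2d$ points $w^*\pm\gamma e_k$ have nonnegative inner product with every $y_tx_t$. They have norm at most $2$, so they are candidates in the first epoch. By (R2), the matrix $H_0'$ returned by an epoch satisfies
$$\frac{\kappa^2}{4J^2}H_J\preceq H_0'\preceq\frac{\kappa^2}{J^2}H_J .$$
The upper bound and Lemma 3.5 show inductively that these points are candidates in every epoch. The lower bound and Lemma 3.6 give
$$\log\det H_0'-\log\det H_0\ge\frac{\kappa J}{36}-d\log\frac{4J^2}{\kappa^2}\ge d\log(2d),$$
by the choice of $C_1$.

Since $w^*+\gamma e_k$ and $w^*-\gamma e_k$ are both candidates, every diagonal entry of $H_0$ is at most $(\kappa/\gamma)^2$. Hadamard's inequality gives $\det H_0\le(\kappa/\gamma)^{2d}$ in every epoch. Initially $\det H_0=(\kappa/2)^{2d}$. Hence at most $2\log(2/\gamma)/\log(2d)$ epochs are completed.

Each epoch, including a final incomplete one, has at most $2BJ=O(\Lambda J^{3/2}/\varepsilon)$ mistakes. Multiplying gives the theorem. ∎

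## 4 Lower Bounds for Private Online Learning

Section 4.1 proves that private algorithms cannot compress Gaussian samples. Section 4.2 uses this to build a hard sequence with inverse-polynomial margin. Section 4.3 concatenates such sequences. Notation is independent of Section 3, and $d$ is sufficiently large.

### 4.1 Privately Compressing Gaussian Samples

Let $L=\lceil\log_2d\rceil$ and $b=\lfloor d/(4L)\rfloor$. Let $A\in\mathbb R^{Lb\times d}$ have independent standard Gaussian entries, and split it into blocks $A_1,\dots,A_L$ of $b$ rows. Define
$$D=\frac1{\sqrt b}\operatorname{diag}(2I_b,4I_b,\dots,2^LI_b),\qquad \Sigma=I+A^\top D^2A,\qquad \nu=1+\sum_{l=1}^L4^l .$$
Then $\mathbb E\Sigma=\nu I$, $d^2\le\nu\le6d^2$, $\operatorname{tr}D^2=\nu-1$ and $\|D\|_{\rm op}^2\le\nu/b$.

**Proposition 4.1.** *Let $\varepsilon\le1$, $\delta\le(\varepsilon/d)^4$ and $n\le d^{3/2}/(\varepsilon L^7)$. Given $A$, draw $z,z_1,\dots,z_n$ independently from $\mathcal N(0,\Sigma)$. If $Y$ is the output of an $(\varepsilon,\delta)$-DP algorithm on $z_1,\dots,z_n$, then*
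$$\operatorname{ent}(z\mid Y)\ge\frac d2\log(2\pi e\nu)-O(d/L^{1/4}).$$

The first term is the entropy of $\mathcal N(0,\nu I)$. Knowing $A$ would reduce it by $\Omega(d\log d)$.

We begin with a fingerprinting bound. Put
$$S_i=\Sigma^{-1/2}z_iz_i^\top\Sigma^{-1/2}-I,\qquad G=\mathbb E\Big[\sum_iS_i\ \Big|\ A,Y\Big].$$

**Lemma 4.2.** $\mathbb E\|G\|_F^2\le Cn^2\varepsilon^2$.

*Proof.* Fix $A$, and write $\Gamma=\mathbb E\|G\|_F^2=\sum_i\mathbb E\langle G(Y),S_i\rangle$. Let $Y'$ be the output when $z_i$ is replaced by an independent copy. The laws of $U=\langle G(Y),S_i\rangle$ and $U'=\langle G(Y'),S_i\rangle$ are $(\varepsilon,\delta)$-close.

By independence, $\mathbb EU'=0$ and $\mathbb EU'^2=2\Gamma$. Also, $\mathbb E\|G\|_F^4\le n^4\,\mathbb E\|S_1\|_F^4$. By Cauchy–Schwarz, both $\mathbb EU^2$ and $\mathbb EU'^2$ are at most $n^2\,\mathbb E\|S_1\|_F^4\le Cn^2d^4$.

Let $p,p'$ be densities of the two laws, and put $r=(p-e^\varepsilon p')_++(p'-e^\varepsilon p)_+$. Then
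$$|p-p'|\le2\varepsilon p'+r,\qquad \int r\le2\delta,\qquad r\le p+p'.$$
Hence
$$\mathbb EU\le2\varepsilon\,\mathbb E|U'|+\sqrt{2\delta(\mathbb EU^2+\mathbb EU'^2)}\le2\varepsilon\sqrt{2\Gamma}+C\sqrt\delta\,nd^2 .$$
Summing over $i$ gives $\Gamma\le3n\varepsilon\sqrt\Gamma+Cn^2\varepsilon^2$, which proves the lemma. ∎

Let $f_Y(A)$ be the posterior density of $A$ with respect to its Gaussian prior. If $\phi_A$ is the density of the dataset $\mathbf z$ and $\bar\phi=\mathbb E_A\phi_A$, then
$$f_Y(A)=\mathbb E[\phi_A(\mathbf z)/\bar\phi(\mathbf z)\mid Y].$$
Up to a power of $\det\Sigma$, this is a Laplace transform evaluated at $\Sigma^{-1}$. It is almost surely finite on a countable dense set of positive definite matrices, and so by monotonicity on all of them. It is therefore smooth and positive. Differentiating shows that the derivative of $\log f_Y$ along a change $\dot\Sigma$ is
$$\tfrac12\big\langle G,\ \Sigma^{-1/2}\dot\Sigma\,\Sigma^{-1/2}\big\rangle.\tag{4}$$

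Consider the following $L$ moves on $A$, given $Y$.

- **Move $0$.** Redraw $A_1$ from its posterior given the other blocks.
- **Move $l$, for $1\le l<L$.** Let $SO(2b)$ act on the rows of blocks $l$ and $l+1$. Draw $U$ with density proportional to $f_Y(UA)$ with respect to Haar measure, and replace $A$ by $UA$.

The prior is invariant under these rotations, so every move preserves the posterior. The *reference law* of the drawn matrix is standard Gaussian for move $0$, and Haar for the other moves.

**Lemma 4.3.** *When $A$ has the posterior law, the expected KL divergence of each move's draw from its reference law is at most $Cn^2\varepsilon^2/b$.*

*Proof.* The matrix $W=DA\Sigma^{-1/2}$ has operator norm at most $1$, and $\Sigma\succeq I$.

For move $0$, we have $\dot\Sigma=\frac4b(\dot A_1^\top A_1+A_1^\top\dot A_1)$. Therefore
$$\|\Sigma^{-1/2}\dot\Sigma\,\Sigma^{-1/2}\|_F\le\frac4{\sqrt b}\|\dot A_1\|_F .$$
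By (4), the squared gradient of the log-density is at most $4\|G\|_F^2/b$.

For move $l$, take $\dot A=XA$ with $X$ skew-symmetric and supported on blocks $l,l+1$. Then
$$\Sigma^{-1/2}\dot\Sigma\,\Sigma^{-1/2}=W^\top(DXD^{-1}-D^{-1}XD)W .$$
Adjacent blocks of $D$ differ by a factor $2$, so this has Frobenius norm at most $\frac32\|X\|_F$. The squared gradient is thus at most $\|G\|_F^2$.

In both cases the gradient is evaluated at the new state, which again has the posterior law. Fact 2.3 and Lemma 4.2 finish the proof. ∎

Starting at $A^{(0)}=A$, perform $R=\lceil L^{17/4}\rceil$ moves with independent, uniformly random types. Let $A^{(R)}$ be the result, so that $(Y,A^{(R)})$ has the same law as $(Y,A)$. Let $\mathbf U$ list the rotations drawn, and let $N$ stack the matrices drawn in moves of type $0$.

Condition on $Y$, $A^{(0)}$ and the types. By the chain rule and Lemma 4.3, the expected divergence of $(\mathbf U,N)$ from the product of the reference laws is at most
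$$\mathcal K:=CRn^2\varepsilon^2/b=O(b^2L^{-27/4}).\tag{5}$$
By the chain rule again, $\mathcal K$ also bounds the expected divergence of $\mathbf U$, and that of $N$ given $\mathbf U$.

We can write
$$A^{(R)}=\Pi A^{(0)}+\Theta N,\qquad \Pi\Pi^\top+\Theta\Theta^\top=I,\tag{6}$$
where $\Pi$ and $\Theta$ depend only on the types and on $\mathbf U$. Indeed, a rotation maps $(\Pi,\Theta)$ to $(U\Pi,U\Theta)$. Move $0$ maps it to $(P\Pi,[P\Theta,\ E])$, where $P$ zeroes the first block and $E$ embeds $\mathbb R^b$ as the first block. Since $PP^\top+EE^\top=I$, both operations preserve (6).

The quantity $\Psi=\|D\Pi\|_F^2/\nu\in[0,1]$ measures how much of the starting point survives.

**Lemma 4.4.** $\mathbb E\Psi=O(L^{-5/4})$.

*Proof.* Suppose first that the rotations are independent and Haar. Let $v_l$ be the expected squared Frobenius norm of row block $l$ of $\Pi$, divided by $b$. Initially every $v_l$ equals $1$. Move $0$ sets $v_1$ to zero, and move $l$ averages $v_l$ and $v_{l+1}$.

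Thus $v_l$ is the probability that the following walk on $\{1,\dots,L\}$, started at $l$, survives $R$ steps. The walk moves to each neighbor with probability $1/(2L)$, and at state $1$ it is killed with probability $1/L$.

The function $\varphi(l)=Ll(2L+1-l)\le2L^3$, taken to be zero after killing, decreases by at least $1$ in expectation at each step while the walk is alive. The expected lifetime is therefore at most $2L^3$. Markov's inequality gives $v_l\le2L^3/R$, so $\mathbb E\Psi\le2L^{-5/4}$ under the reference law.

For fixed types, $\Pi$ is a product of rotations and projections. Since $\|D\|_{\rm op}^2\le\nu/b$, the function $\Psi$ is $2\sqrt{R/b}$-Lipschitz in $\mathbf U$. By Fact 2.3 and (5), passing to the actual law increases its expectation by at most $C\sqrt{R\mathcal K}/b=O(L^{-5/4})$. ∎

*Proof of Proposition 4.1.* We use one elementary inequality. If $V\in\mathbb R^p$ has divergence $k$ from $\mathcal N(0,I)$, then
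$$\operatorname{ent}(V)\ge\frac p2\log(2\pi e)-k-\sqrt{pk}.\tag{7}$$
To see this, note that $\operatorname{ent}(V)=\frac p2\log(2\pi)+\frac12\mathbb E\|V\|^2-k$. For $t>0$, the variational formula for KL divergence gives
$$-t\,\mathbb E\|V\|^2\le k-\tfrac p2\log(1+2t)\le k-pt+pt^2 .$$
Optimizing over $t$ yields $\mathbb E\|V\|^2\ge p-2\sqrt{pk}$, which proves (7).

Let $m=\lceil b/L^3\rceil$. Take fresh standard Gaussian matrices $Z\in\mathbb R^{m\times Lb}$ and $Z'\in\mathbb R^{m\times d}$, and put $X=ZDA^{(R)}+Z'$. Each row of $X$ has the same joint law with $Y$ as $z$ does. Therefore
$$m\operatorname{ent}(z\mid Y)\ge\operatorname{ent}(X\mid Y)\ge\operatorname{ent}(X\mid Y,A^{(0)},\text{types},\mathbf U,Z).$$

Under the last conditioning, $X$ is a translate of $ZD\Theta N+Z'$. If $N$ were standard Gaussian, the columns of this matrix would be independent centered Gaussians with covariance
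$$S=I_m+ZQZ^\top,\qquad\text{where } Q=D\Theta\Theta^\top D .$$
By data processing, the expected conditional divergence of $S^{-1/2}(ZD\Theta N+Z')$ from the standard Gaussian is at most $\mathcal K$. Applying (7) and Jensen's inequality,
$$m\operatorname{ent}(z\mid Y)\ge\frac{md}2\log(2\pi e)+\frac d2\,\mathbb E\log\det S-\mathcal K-\sqrt{md\,\mathcal K}.\tag{8}$$

It remains to bound the determinant. By (6), $1+\operatorname{tr}Q=\nu(1-\Psi)$ and $Q\preceq D^2$. Hence
$$\mathbb E_ZS=\nu(1-\Psi)I_m,\qquad \mathbb E_Z\|S-\mathbb E_ZS\|_F^2=m(m+1)\operatorname{tr}Q^2\le m(m+1)\nu^2/b .$$
Every eigenvalue $\lambda$ of $S/\nu$ is at least $1/\nu$, so concavity of the logarithm gives $\log\lambda\ge-CL|\lambda-1|$. Using Lemma 4.4,
$$\mathbb E\log\det S\ge m\log\nu-CLm\Big(\mathbb E\Psi+\sqrt{(m+1)/b}\Big)\ge m\log\nu-O(mL^{-1/4}).$$
Finally, (5) gives $\mathcal K/(md)=O(L^{-19/4})$. Substitute both bounds in (8) and divide by $m$. ∎

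### 4.2 Halfspaces with Inverse-Polynomial Margin

**Proposition 4.5.** *Let $d^{-2}\le\varepsilon\le1$ and $\delta\le(\varepsilon/d)^4$. There are $n=\Theta(d^{3/2}/(\varepsilon\log^7d))$ and a distribution over length-$n$ sequences with margin $d^{-2}$ on which every $(\varepsilon,\delta)$-DP learner makes at least $n/8$ mistakes in expectation.*

*Proof.* Let $K=\lfloor d/4\rfloor$ and $\rho=d^{1/3}$. Let $n$ be the largest multiple of $K$ not exceeding $d^{3/2}/(\varepsilon L^7)$. Draw $A$ as above and, independently, draw $g_1,\dots,g_K\sim\mathcal N(0,100\rho^2I)$.

The sequence has $K$ stages of $n/K$ examples each. An example of stage $k$ is $(x^{(k)},y)$, where
$$x^{(k)}=z+y\rho e_1+\sum_{j\le k}\xi_jg_j.\tag{9}$$
Here $z\sim\mathcal N(0,\Sigma)$, the uniform sign $y$, and the uniform bits $\xi_j\in\{0,1\}$ are drawn afresh for every example. The learner receives $x/\max(d^2,\|x\|)$ in place of $x$. We absorb this fixed map into the learner and its hypotheses.

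*The entropy grows little.* Let $h_k$ be the hypothesis announced at a uniformly random time of stage $k$, and put $Y=(g_1,\dots,g_K,h_1,\dots,h_K)$. The examples depend on $A$ only through their vectors $z$, so $Y$ is the output of an $(\varepsilon,\delta)$-DP algorithm on those $n$ vectors.

Draw one fresh tuple $(z,y,\xi_1,\dots,\xi_K)$, and define $x^{(0)},\dots,x^{(K)}$ by (9). All entropies below are finite, because each vector has a finite second moment and an independent standard Gaussian summand.

We have $\operatorname{ent}(x^{(0)}\mid Y)\ge\operatorname{ent}(z\mid Y)$. Also,
$$\mathbb E\|x^{(K)}\|^2/d=\nu+\rho^2/d+50K\rho^2=(1+o(1))\nu .$$
Since Gaussians maximize entropy for a given second moment, $\operatorname{ent}(x^{(K)}\mid Y)\le\frac d2\log(2\pi e\nu)+o(d)$.

Moreover, $\operatorname{ent}(x^{(k)}\mid Y,\xi_k)=\operatorname{ent}(x^{(k-1)}\mid Y)$. Telescoping and applying Proposition 4.1,
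$$\sum_{k=1}^KI(\xi_k;x^{(k)}\mid Y)=\operatorname{ent}(x^{(K)}\mid Y)-\operatorname{ent}(x^{(0)}\mid Y)=o(d).\tag{10}$$

*Accurate hypotheses make it grow.* Let $\mathrm{err}_k=\Pr[h_k(x^{(k)})\ne y]$. Each hypothesis is announced before its example is drawn, so stage $k$ has $(n/K)\,\mathrm{err}_k$ expected mistakes.

For $k\ge2$, consider the event
$$h_k(x^{(k)})\ne h_{k-1}(x^{(k)}).$$
If $\xi_k=0$, then $h_{k-1}$ errs on $x^{(k)}$ with probability $\mathrm{err}_{k-1}$. If $\xi_k=1$, it errs with probability at least $0.46$. Indeed, $(y,g_k)$ is independent of $h_{k-1}$ and of the remaining terms in (9), and the laws of $g_k+\rho e_1$ and $g_k-\rho e_1$ have total variation distance at most $0.08$.

The error probabilities of $h_k$ given $\xi_k=0$ and given $\xi_k=1$ sum to $2\,\mathrm{err}_k$. So the probability of the event given $\xi_k=1$ exceeds its probability given $\xi_k=0$ by at least $0.46-2\,\mathrm{err}_k-\mathrm{err}_{k-1}$. Since $\xi_k$ is independent of $Y$, data processing and Pinsker's inequality give
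$$I(\xi_k;x^{(k)}\mid Y)\ge\tfrac12\,(0.46-2\,\mathrm{err}_k-\mathrm{err}_{k-1})_+^2 .$$

By (10) and Cauchy–Schwarz, the average of the $\mathrm{err}_k$ is at least $0.46/3-o(1)$. The learner therefore makes at least $n/7$ mistakes in expectation.

*The margin.* The orthogonal complement $V$ of the rows of $A$ and the vectors $g_j$ is a uniformly random subspace of dimension at least $d/2$. Let $w$ be the normalized projection of $e_1$ onto $V$. With probability $1-o(1)$ we have $\langle w,e_1\rangle\ge\frac12$. For every example,
$$y\langle w,x\rangle=\rho\langle w,e_1\rangle+y\langle w,z\rangle,$$
and $\langle w,z\rangle$ is standard Gaussian given $A$ and the $g_j$. Since $n\le d^{7/2}$, with probability $1-o(1)$ all examples satisfy $y\langle w,x\rangle\ge1$.

Gaussian tail bounds also show that, with probability $1-o(1)$, all examples have $\|z\|=O(d^{3/2}\sqrt L)$, and $\sum_j\|g_j\|=O(d^{11/6})$. In that case $\|x\|\le d^2$ for all examples.

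Hence the rescaled sequence has margin $d^{-2}$ with probability $1-o(1)$. Conditioning on this event changes the expected number of mistakes by $o(n)$. ∎

### 4.3 Smaller Margins and Grids

Apply Proposition 4.5 in a dimension $p$ to be chosen, and let $\eta=1/(8p^2)$. Round each coordinate of each example toward zero to a multiple of $2^{-q}$, where $q=O(\log p)$ is large enough to leave margin $4\eta$. This is a fixed map on individual examples, so the lower bound still holds.

Draw $M$ independent rounded sequences, indexed by $r=0,\dots,M-1$, with unit witnesses $w_r$. Put
$$v_r=\sum_{r'<r}\eta^{r'}w_{r'},$$
so that $\|v_r\|\le8/7$. Concatenate the sequences. In sequence $r$, append to each point $x$ an offset $o$ obtained by rounding $-\langle v_r,x\rangle$ with error at most $\eta^M$. Every example then satisfies
$$y(\langle v_M,x\rangle+o)\ge\eta^r\Big(4\eta-\frac87\eta\Big)-\eta^M\ge\eta^M.\tag{11}$$

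Condition on the sequences before $r$. Then $v_r$ is fixed, and appending the offset is again a fixed map on examples. With the earlier examples hardwired, the learner is an $(\varepsilon,\delta)$-DP learner for sequence $r$. By Proposition 4.5, it errs in expectation on at least one eighth of each sequence. The total length is
$$\Theta\!\left(\frac{Mp^{3/2}}{\varepsilon\log^7p}\right).\tag{12}$$
In both applications below, $\sqrt d\le p\le d$, so the conditions of Proposition 4.5 on $\varepsilon$ and $\delta$ hold.

*Proof of Theorem 1.2.* Take $p=d-1$ and use exact offsets. The points $(x,o)/2$ lie in the unit ball, and $\|(v_M,1)\|\le2$. By (11), the margin is at least $\eta^M/4$. Choose
$$M=\left\lfloor\frac{\log(1/(4\gamma))}{\log(1/\eta)}\right\rfloor .$$
For $\gamma\le d^{-3}$ we have $M\ge1$ and $M=\Theta(\log(1/\gamma)/\log d)$. So (12) has the order claimed for $T_0$. By averaging, some fixed sequence forces $T_0/8$ expected mistakes. If $T>T_0$, pad this sequence by repeating its last example. ∎

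*Proof of Theorem 1.3.* By Cramer's rule, every affine threshold function on $\{0,\dots,X\}^d$ has a strictly separating integer representation with coefficients of magnitude $(dX)^{O(d)}$ (see [MT94]). After the map $x\mapsto(x,1)/(X\sqrt{d+1})$, the margin satisfies $\log(1/\gamma)=O(d\log(dX))$. Theorem 1.1 gives the upper bound.

For the lower bound, take $p=\lfloor cd/\log d\rfloor$. Each rounded coordinate of $x$ is an affine function of $q+2$ binary digits. For small $c$, all these digits fit into $d/2$ grid coordinates. Use $\lfloor d/2\rfloor$ further coordinates $c_k\in\{0,\dots,X\}$ to encode the offset as
$$o=-2+4\sum_{k=1}^{\lfloor d/2\rfloor}c_k(X+1)^{-k}.$$
The rounding error is at most $4(X+1)^{-\lfloor d/2\rfloor}$. This is at most $\eta^M$ for some $M=\Theta(d\log(X+1)/\log d)$.

The pair $(x,o)$ is an affine function of the grid point, so by (11) the labels are realized by an affine threshold function. Substituting $p$ and $M$ in (12) gives the stated bound. ∎

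## References

- [AFKT23] H. Asi, V. Feldman, T. Koren, K. Talwar. Near-optimal algorithms for private online optimization in the realizable regime. ICML 2023. arXiv:2302.14154.
- [AKTVZ23] D. Alabi, P. Kothari, P. Tankala, P. Venkat, F. Zhang. Privately estimating a Gaussian: efficient, robust, and optimal. STOC 2023.
- [ALPC19] E. Aras, K.-Y. Lee, A. Pananjady, T. Courtade. A family of Bayesian Cramér–Rao bounds, and inequalities for log-concave priors. ISIT 2019.
- [BBDS12] J. Blocki, A. Blum, A. Datta, O. Sheffet. The Johnson–Lindenstrauss transform itself preserves differential privacy. FOCS 2012.
- [BF26] M. Bun, W. Fang. Privately learning decision lists and a differentially private Winnow. arXiv:2602.07370.
- [BHS23] G. Brown, S. Hopkins, A. Smith. Fast, sample-efficient, affine-invariant private mean and covariance estimation for subgaussian distributions. COLT 2023.
- [BUV14] M. Bun, J. Ullman, S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC 2014.
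- [CLNSS24] E. Cohen, X. Lyu, J. Nelson, T. Sarlós, U. Stemmer. Lower bounds for differential privacy under continual observation and online threshold queries. COLT 2024.
- [CWZ23] T. Cai, Y. Wang, L. Zhang. Score attack: a lower bound technique for optimal differentially private learning. Preprint, 2023.
- [DR14] C. Dwork, A. Roth. *The Algorithmic Foundations of Differential Privacy*. 2014.
- [DSS24] D. Dmitriev, K. Szabó, A. Sanyal. On the growth of mistakes in differentially private online learning: a lower bound perspective. COLT 2024.
- [DV04] J. Dunagan, S. Vempala. Optimal outlier removal in high-dimensional spaces. *J. Comput. Syst. Sci.*, 2004.
- [ENNV25] A. Ene, H. L. Nguyen, T. D. Nguyen, A. Vladu. Solving linear programs with differential privacy. 2025.
- [FZ21] V. Feldman, T. Zrnic. Individual privacy accounting via a Rényi filter. NeurIPS 2021.
- [GL21] N. Golowich, R. Livni. Littlestone classes are privately online learnable. NeurIPS 2021.
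- [HAK07] E. Hazan, A. Agarwal, S. Kale. Logarithmic regret algorithms for online convex optimization. *Machine Learning*, 2007.
- [JRSS23] P. Jain, S. Raskhodnikova, S. Sivakumar, A. Smith. The price of differential privacy under continual observation. ICML 2023.
- [KLNRS11] S. Kasiviswanathan, H. Lee, K. Nissim, S. Raskhodnikova, A. Smith. What can we learn privately? *SIAM J. Comput.*, 2011.
- [KLSU19] G. Kamath, J. Li, V. Singhal, J. Ullman. Privately learning high-dimensional distributions. COLT 2019.
- [KMMNS23] H. Kaplan, Y. Mansour, S. Moran, K. Nissim, U. Stemmer. On differentially private online predictions. arXiv:2302.14099.
- [KMMST25] H. Kaplan, Y. Mansour, S. Moran, U. Stemmer, N. Tur. On differentially private linear algebra. STOC 2025.
- [KMS22] G. Kamath, A. Mouzakis, V. Singhal. New lower bounds for private estimation and a generalized fingerprinting lemma. NeurIPS 2022.
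- [Led01] M. Ledoux. *The Concentration of Measure Phenomenon*. AMS, 2001.
- [Lit88] N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. *Machine Learning*, 1988.
- [LWY25] B. Li, W. Wang, P. Ye. Private online learning against an adaptive adversary: realizable and agnostic settings. arXiv:2510.00574.
- [Lyu25] X. Lyu. Private learning of Littlestone classes, revisited. arXiv:2510.00076.
- [Mec19] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups*. Cambridge University Press, 2019.
- [MT94] W. Maass, G. Turán. How fast can a threshold gate learn? In *Computational Learning Theory and Natural Learning Systems*, 1994.
- [Nar24] S. Narayanan. Better and simpler lower bounds for differentially private statistical estimation. 2024.
- [San26] A. Sanyal. Private online learning and prediction for Littlestone classes. arXiv:2610.06822.
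- [Vai96] P. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Math. Programming*, 1996.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
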